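\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theointro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{deftn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calW}{\mathcal W}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfg}{\mathsf g}
\newcommand{\val}{\operatorname{val}}
\newcommand{\hilb}{\operatorname{hilb}}
\newcommand{\capa}{\operatorname{cap}}
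\newcommand{\card}{\operatorname{Card}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{All $p$-adic paraboloids have restriction exponent
at most $2+\frac{8}{3d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the graph of a nondegenerate quadratic form in $d$ variables
over $\Q_p$. If the form has Witt index $r$, we prove the Fourier
restriction estimate for $q>2+\frac4{2d-r}$, hence in all cases for
$q>2+\frac8{3d}$. For all smaller $q\geq2$, we prove the reverse square
function inequality with its optimal exponent. The proof attaches a
random line to a wave and a valuation to a tube.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\bigskip
\noindent\hfill\hrulefill\hfill\null
\bigskip

A set containing a unit segment in every direction can be very small.
Over a non-archimedean local field this is even the typical situation:
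Caruso \cite{caruso} showed that almost all Kakeya sets have measure
zero, although their neighbourhoods shrink only logarithmically on
average. He viewed this as an average form of the non-archimedean Kakeya
conjecture. That conjecture has since been proved by Arsovski
\cite{arsovski} over $\Q_p$ and by Salvatore \cite{salvatore} in positive
characteristic, through an extension of Dvir's polynomial method
\cite{dvir}. Its maximal version is known as well
\cite{dharmax,salvatore}.

The interest of harmonic analysts in Kakeya sets comes from a stronger
statement, Stein's \emph{restriction conjecture}, in which segments are
replaced by waves that can interfere. Let $Q$ be a nondegenerate
quadratic form in $d$ variables and let $Ef$ be the Fourier transform of
a density $f$ carried by a compact piece of the graph of $Q$. The
conjecture predicts that $\|Ef\|_q\leq C\|f\|_q$ for $q>2+\frac2d$. The
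Stein--Tomas theorem gives this for $q\geq2+\frac4d$.

Over $\R$, the case of a definite form is settled by a recent manuscript
of OpenAI on local smoothing \cite{openai}, from which Temur
\cite{temur} derived the corresponding square function estimates.
Indefinite forms are less well understood, because their graphs contain
linear subspaces along which waves add up coherently. For forms of
balanced signature, the best published exponents we know of are still
$2+\frac4d+O(d^{-2})$ \cite{BG,HI}. Over $\Q_p$ this difficulty cannot be
avoided. Indeed, the \emph{Witt index} $r$ of $Q$, that is the largest
dimension of a subspace on which $Q$ vanishes, always satisfies
$\frac d2-2\leq r\leq\frac d2$. The $p$-adic problem was formulated by
Hickman and Wright \cite{HW}, who proved the Stein--Tomas theorem and
treated the case $d=1$.

\medskip

Our first result covers at least two thirds of the distance between the
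Stein--Tomas exponent and the conjectured one, for every prime, every
dimension and every form. We set:
$$q_r=2+\frac4{2d-r}\;\leq\;2+\frac8{3d}.$$

\begin{theointro}[\emph{cf} Corollary~\ref{cor:global}]
\label{intro:restriction}
Over $\Q_p$, the operator $E$ is bounded from $L^{q_r}$ to $L^q$ for all
$q>q_r$.
\end{theointro}

When $r=0$ this is the full conjectured range. When $r>0$ we do not
reach the conjectured exponent. What the method determines exactly is
the amount of constructive interference between wave packets. Cut the
domain of $f$ into balls $\theta$ of radius $R^{-1/2}$ and write
$f=\sum_\theta f_\theta$ accordingly.

\begin{theointro}[\emph{cf} Corollary~\ref{cor:square}]
\label{intro:square}
For $2\leq q\leq q_r$ and $\varepsilon>0$, we have on the ball of radius
$R$:
$$\|Ef\|_q\leq C_\varepsilon\,
R^{\frac r2\left(\frac12-\frac1q\right)+\varepsilon}\,
\Big\|\Big(\sum_\theta|Ef_\theta|^2\Big)^{1/2}\Big\|_q .$$
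The exponent $\frac r2(\frac12-\frac1q)$ is optimal.
\end{theointro}

Both theorems follow from one weighted inequality, of the kind proposed
by Stein, which bounds $\int|Ef|^2w$ by means of a maximal function of
the weight $w$. With the usual Kakeya maximal function, such inequalities
are known to fail by a power of $R$ in the real setting \cite{cairo}. We
use a larger maximal function, which is allowed to zoom in on $w$ at the
scales where $w$ occupies few instants of time. We bound it by a
refinement of Arsovski's method. We then show, by following the entropy
of a random line, that it accounts for all the interference except that
coming from isotropic subspaces.

\bigskip

Here is the plan. In Section~\ref{sec:results} we state the weighted
inequality and deduce the two theorems above. Section~\ref{sec:algebraic}
is purely algebraic: it attaches a capacity to a family of tubes and
gives the rules it obeys. Section~\ref{sec:proofs} contains the proof of
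the weighted inequality. The facts we need about entropy are gathered in
Appendix~\ref{app:entropy}.

\section{Non-archimedean waves and tubes}
\label{sec:results}

We fix a prime $p$, an integer $d\geq1$ and a nondegenerate quadratic
form $Q$ on $\Q_p^d$ of Witt index $r$. After rescaling, we may and do
assume that its coefficients lie in $\Z_p$. Let $B$ be the symmetric
matrix defined by $Q(\xi+\eta)=Q(\xi)+B\xi\cdot\eta+Q(\eta)$. Vectors
carry the maximum norm, $\B_R$ is the closed ball of centre $0$ and
radius $R$ in $\Q_p^{1+d}$, and Haar measures give mass $1$ to unit
balls.

\subsection{The extension operator}

Let $\chi$ be an additive character of $\Q_p$ with kernel $\Z_p$. For
$f\in L^2(\Z_p^d)$, we define:
$$Ef(t,x)=\int_{\Z_p^d}f(\xi)\,\chi\big(x\cdot\xi+tQ(\xi)\big)\,d\xi
\qquad(t\in\Q_p,\ x\in\Q_p^d).$$
If $\theta\subset\Z_p^d$ is a ball, we set $f_\theta=f\cdot1_\theta$.

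Let $N=p^{2a}$. The \emph{caps} at scale $N$ are the cosets of
$p^a\Z_p^d$ in $\Z_p^d$. We bring $\B_N$ back to the unit ball by
setting, for $z=(t,x)\in\Z_p^{1+d}$:
$$F(z)=Ef(z/N)\quad\text{and}\quad F_\theta(z)=Ef_\theta(z/N).$$
These functions depend only on $z$ modulo $N$. Plancherel's theorem in
the variable $x$ gives:
\begin{equation}
\label{eq:plancherel}
\int_{\Z_p^{1+d}}|F_\theta|^2\leq N^{-d}\,\|f_\theta\|_2^2.
\end{equation}

\subsection{Tubes}

\begin{deftn}
Let $0\leq\gamma\leq\alpha$ be integers. A \emph{tube} of shape
$(\gamma,\alpha)$ and direction $v$ is a set of the form:
\begin{equation}
\label{eq:tube}
A=\big\{(t,x)\in\Z_p^{1+d}\;:\;t\equiv t_0\ (\mathrm{mod}\ p^\gamma),\ \
x\equiv x_0+(t-t_0)v\ (\mathrm{mod}\ p^\alpha)\big\}
\end{equation}
with $t_0\in\Z_p$ and $x_0,v\in\Z_p^d$. We call $\alpha$ its
\emph{depth}.
\end{deftn}

The parameters $t_0,x_0,v$ can always be chosen with entries in $\Z$.
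Tubes of shape $(\alpha,\alpha)$ are balls. We will use three operations.
If $\gamma+l\leq\alpha$, the tube $A$ is the disjoint union of $p^l$
\emph{slices} of shape $(\gamma+l,\alpha)$. It is also the disjoint union
of $p^{dl}$ \emph{strands} of shape $(\gamma,\alpha+l)$ and direction
$v$. This second partition depends on the choice of $v$, which $A$
determines only modulo $p^{\alpha-\gamma}$. Finally, replacing $\alpha$
by $\alpha'\in[\gamma,\alpha]$ in \eqref{eq:tube} gives the
\emph{thickening} of $A$ of depth $\alpha'$.

At scale $N=p^{2a}$, a tube of shape $(0,a)$ is called \emph{long}. Given
a cap $\theta$ and a point $z$, we denote by $A(z,\theta)$ the long tube
through $z$ of direction $-B\xi$, where $\xi$ is any point of $\theta$.

\subsection{The weighted inequality and its consequences}

\begin{theo}
\label{theo:main}
Let $\nu\geq d+1-\frac r2$ be a real number and let $\varepsilon>0$.
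There exist an integer $s\geq1$ and a constant $C$ with the following
property. Let $N=p^{2sn}$ with $n\geq1$, let $f\in L^2(\Z_p^d)$, and let
$w\geq0$ be a function on $\Z_p^{1+d}$ depending only on $z$ modulo $N$.
Then there is a function $U$ on long tubes, with values in $[0,\max w]$,
such that:
\begin{enumerate}[(a)]
\item
$\displaystyle\int|F|^2w\leq CN^\varepsilon\sum_{\theta}
\int|F_\theta(z)|^2\,U\big(A(z,\theta)\big)\,dz$, the sum running over
all caps;
\item for all $u>0$, the union of the long tubes with $U\geq u$ has
measure at most $CN^{r/2+\varepsilon}u^{-\nu}\int w^\nu$.
\end{enumerate}
\end{theo}

The proof is given in Section~\ref{sec:proofs}. In the rest of the
present section, $\lesssim$ hides constants which are independent of $f$
and of the scale, and $\varepsilon$ may change from line to line. We will
use twice the following remark: if a function $G$ on a probability space
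satisfies $0\leq G\leq N^{d+1}$ and $\P[G\geq u]\leq Ku^{-\nu}$ with
$K\geq1$, then $\int G^\nu\lesssim K\log N$. Note that
$\max w\leq N^{d+1}$ when $\|w\|_\nu=1$.

\begin{cor}
\label{cor:square}
Let $2\leq q\leq q_r$ and let $R$ be an even power of $p$. With $\theta$
running over the caps at scale $R$, we have:
$$\|Ef\|_{L^q(\B_R)}\lesssim
R^{\frac r2\left(\frac12-\frac1q\right)+\varepsilon}
\Big\|\Big(\sum_\theta|Ef_\theta|^2\Big)^{1/2}\Big\|_{L^q(\B_R)}$$
for all $\varepsilon>0$. This fails for all $\varepsilon<0$.
\end{cor}

\begin{proof}
The case $q=2$ is orthogonality. Otherwise let $\nu$ be the exponent
conjugate to $\frac q2$. The condition $q\leq q_r$ means exactly that
$\nu\geq d+1-\frac r2$. Assume first that $R=N=p^{2sn}$. Let
$\|w\|_\nu=1$ and let $G(z)$ be the maximum of $U$ over the long tubes
through $z$. By (b), $\|G\|_\nu\lesssim N^{r/(2\nu)+\varepsilon}$. By (a)
and H\"older's inequality:
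$$\int|F|^2w\lesssim N^{r/(2\nu)+\varepsilon}\,
\Big\|\sum_\theta|F_\theta|^2\Big\|_{q/2}.$$
We conclude by duality, since $\frac1\nu=1-\frac2q$. For a general large
$R$, choose $N=p^{2sn}$ with $N\leq R<p^{2s}N$ and cut $\B_R$ into balls
of radius $N$. The estimate holds on each of them because translating
$Ef$ amounts to modulating $f$. Moreover a cap at scale $N$ is a union of
at most $p^{sd}$ caps at scale $R$.

For the last claim, write $R=p^{2a}$ and choose a direct summand $W$ of
$\Z_p^d$ of rank $r$ on which $Q$ vanishes. Let $f$ be the indicator
function of $W+R\Z_p^d$. On $\B_R$, the function $Ef$ equals $R^{r-d}$
where $x\cdot W\subset\Z_p$, which is a proportion $R^{-r}$ of the ball.
There are $R^{r/2}$ nonzero functions $|Ef_\theta|$. Each equals
$R^{r/2-d}$ where $x\cdot p^aW\subset\Z_p$, a proportion $R^{-r/2}$ of
the ball, and vanishes elsewhere. The ratio of the two norms is thus at
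least $R^{r/4-r/(2q)}$.
\end{proof}

For the next corollary we need the $p$-adic Kakeya theorem, in the
quantitative form due to Dhar \cite{dhar}: \emph{a subset of
$(\Z/p^a\Z)^k$ containing a line in a proportion $\sigma$ of all
directions has density at least
$\sigma\cdot\big(2(a+\lceil\log_pk\rceil)\big)^{-k}$.}

\begin{cor}
\label{cor:local}
For all $\varepsilon>0$ and $R\geq1$, we have
$\|Ef\|_{L^{q_r}(\B_R)}\lesssim R^\varepsilon\|f\|_{q_r}$.
\end{cor}

\begin{proof}
We take $q=q_r$ and $\nu=d+1-\frac r2$, and we may assume that
$R=N=p^{2sn}$. Let $\|w\|_\nu=1$ and let $G(\xi)$ be the maximum of $U$
over the long tubes of direction $-B\xi$. Modulo $p^{sn}$, long tubes are
lines. If $\{G\geq u\}$ has measure $\sigma$, the lines with $U\geq u$
cover a proportion at least $\frac12|\det B|\,\sigma$ of all directions.
Dhar's theorem and (b) therefore give
$\|G\|_\nu\lesssim N^{r/(2\nu)+\varepsilon}$. By (a) and
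\eqref{eq:plancherel}:
$$\int|F|^2w\lesssim N^{-d+\varepsilon}\int|f|^2G
\lesssim N^{-d+r/(2\nu)+\varepsilon}\,\|f\|_q^2.$$
By duality, the same bound holds for $\|F\|_q^2$. Finally
$\|Ef\|_{L^q(\B_N)}^2=N^{(d+1)(1-1/\nu)}\|F\|_q^2$, and
$(d+1)(1-\frac1\nu)-d+\frac r{2\nu}=0$.
\end{proof}

\begin{cor}
\label{cor:global}
For all $q>q_r$, we have $\|Ef\|_{L^q(\Q_p^{1+d})}\lesssim\|f\|_{q_r}$.
\end{cor}

\begin{proof}
We adapt Tao's $\varepsilon$-removal argument \cite{tao}. Assume
$\|f\|_{q_r}=1$ and write $e_z(\xi)=\chi(x\cdot\xi+tQ(\xi))$ for
$z=(t,x)$. Let $R\geq1$ be a power of $p$ and let $\theta$ be a ball of
radius $1/R$. Translating $\xi$ shows that $\int_\theta e_z=0$ if
$\|x\|>\max(|t|,R)$. Expanding the square gives
$|\int_\theta e_z|^2\lesssim|t|^{-d}$. Hence
$|\int_\theta e_z|\lesssim\|z\|^{-d/2}$ when $\|z\|>R$.

Consider at most $M$ points $z_i$ at mutual distances larger than
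$C_0(RM)^2$. If the constant $C_0$ is large, the normalized Gram matrix
of the $e_{z_i}$ on $\theta$ has off-diagonal entries at most $1/M$. Let
$f_i$ be obtained by averaging $fe_{z_i}$ on each ball of radius $1/R$.
Then $\sum_i\|f_i\|_2^2\leq2\|f\|_2^2$ and
$\|f_i\|_\infty\leq\|f\|_\infty$, so $\sum_i\|f_i\|_{q_r}^{q_r}\leq2$ by
interpolation. Since $Ef(z_i+z)=Ef_i(z)$ for $z\in\B_R$,
Corollary~\ref{cor:local} gives:
\begin{equation}
\label{eq:sparse}
\sum_i\int_{z_i+\B_R}|Ef|^{q_r}\lesssim R^\varepsilon.
\end{equation}

The function $Ef$ is constant on unit balls and bounded by $1$. Let $Z$
be a set of $M$ points, lying in distinct unit balls, at which
$|Ef|\geq u$. Fix an integer $J$. Set $R_0=1$ and let $R_{i+1}$ be the
least power of $p$ exceeding $C_0(R_iM)^2$. Let $Z_i$ be the set of
$z\in Z$ such that $z+\B_{R_{i+1}}$ contains at most $M^{1/J}$ times as
many points of $Z$ as $z+\B_{R_i}$. The sets $Z_0,\ldots,Z_{J-1}$ cover
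$Z$. A ball of radius $R_{i+1}$ contains at most $M^{1/J}$ balls of
radius $R_i$ meeting $Z_i$. Thus $Z_i$ is covered by at most $M^{1/J}$
families of balls to which \eqref{eq:sparse} applies, and
$Mu^{q_r}\lesssim JM^{1/J}R_J^\varepsilon$. Here $R_J$ is bounded by a
power of $2M$ depending on $J$. Taking $J$ large and then $\varepsilon$
small, we get $M\lesssim u^{-q'}$ for every $q'>q_r$. The corollary
follows by choosing $q'<q$.
\end{proof}

\section{Algebraic description of tubes}
\label{sec:algebraic}

We will have to apply a Kakeya estimate at each of about $\log N$ scales.
As Kakeya sets of measure zero exist, a comparison of measures loses a
power of $\log N$ each time, which is far too much. We therefore replace
the measure by a Hilbert function, and return to the measure only once,
at the end. The encoding of $b\in\Z$ by $\zeta^b$ is Arsovski's
\cite{arsovski}. Hilbert functions were used in a similar spirit over
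finite fields by Nie and Wang \cite{NW}. In this section, $C$ denotes
constants depending only on $p$ and $d$.

\subsection{The valuation of a tube}

Set $\Lambda=\F_p[\zeta^{\pm1},T^{\pm1},X_1^{\pm1},\ldots,X_d^{\pm1}]$.
To the tube \eqref{eq:tube}, with parameters in $\Z$, we attach the
monomials:
$$Z_0=\zeta,\qquad Z_1=T\zeta^{-t_0},\qquad
Z_{1+i}=X_i\,\zeta^{-x_{0,i}}Z_1^{-v_i}\quad(1\leq i\leq d).$$
They form a basis of the group of all monomials. Any $\Phi\in\Lambda$
expands as a power series in the $Z_i-1$. We give these variables the
weights $1,p^\gamma,p^\alpha,\ldots,p^\alpha$ and define $\val_A(\Phi)$
as the least weight of a term of this expansion. This is a valuation,
nonnegative on $\Lambda$. Since we are in characteristic $p$, we have
$\val_A(Z^b-1)=|b|^{-1}\val_A(Z-1)$ for any monomial $Z$ and any nonzero
integer $b$, where $|b|$ is the $p$-adic absolute value.

\begin{lem}
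\label{lem:val}
Let $A$ be a tube of shape $(\gamma,\alpha)$.
\begin{enumerate}[(a)]
\setlength\itemsep{0pt}
\item If $A'$ is a tube contained in $A$, then $\val_{A'}\geq\val_A$. In
particular $\val_A$ depends only on the set $A$.
\item If $A^+$ is the thickening of $A$ of depth $\alpha'$, then
$\val_{A^+}\geq\min(\val_A,p^{\alpha'})$.
\item The mean of $\val_{A'}$ over the slices $A'$ of shape
$(\gamma+l,\alpha)$ is at most $(1+l)\val_A$. Its mean over the strands
of depth $\alpha+l$ and of a given direction is at most $(1+l)^d\val_A$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{(a)}~Mark with a prime the data of $A'$. We have
$Z_1=Z_1'\zeta^{t_0'-t_0}$ and
$Z_{1+i}=Z'_{1+i}\,\zeta^{b_i}(Z_1')^{v_i'-v_i}$, where
$b=x_0'-x_0-(t_0'-t_0)v$. The inclusion implies that
$\gamma'\geq\gamma$, $\alpha'\geq\alpha$, that $p^\gamma$ divides
$t_0'-t_0$, and that $p^\alpha$ divides $b$ and $p^{\gamma'}(v'-v)$.
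Hence $\val_{A'}(Z_i-1)$ is at least the weight of $Z_i-1$, for all $i$.

\smallskip\noindent
\emph{(b)}~A term involving one of $Z_2-1,\ldots,Z_{d+1}-1$ has weight at
least $p^{\alpha'}$ for $A^+$. The other terms have the same weight for
$A$ and $A^+$.

\smallskip\noindent
\emph{(c)}~Passing to a slice or to a strand changes one variable $Z$, or
$d$ of them, in the following way: $Z-1$, of weight $p^a$, is replaced by
$Z-\zeta^{p^ab}$, of weight $p^{a+l}$, where $0\leq b<p^l$. It suffices
to prove that one such change multiplies the valuation by at most $1+l$
on average over $b$.

The weights of the other variables define a valuation $\val$ on the field
they generate, which we extend to an algebraic closure. Up to a power of
$Z$, the element $\Phi$ is a polynomial in $Z$ with integral
coefficients. It is therefore a product of an integral constant, of
factors $1-\rho Z$ with $\val(\rho)>0$, which contribute nothing, and of
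factors $Z-\rho$ with $\val(\rho)\geq0$. The factor $Z-\rho$ contributes
$\min(p^a,\val(\rho-1))$ before the change and
$\min(p^{a+l},\val(\rho-\zeta^{p^ab}))$ after it. These agree if
$\val(\rho-1)<p^a$. Otherwise, observe that the $b$ for which
$\val(\rho-\zeta^{p^ab})>p^{a+i}$ lie in a single class modulo $p^{i+1}$.
The mean contribution is then at most:
$$p^a+\sum_{i=0}^{l-1}(p^{a+i+1}-p^{a+i})\,p^{-i-1}\leq(1+l)\,p^a,$$
as wanted.
\end{proof}

\subsection{The Hilbert function}

For a finite set $\calS$ of tubes and a real number $u$, let $J(\calS,u)$
be the ideal of those $\Phi$ with $\val_A(\Phi)\geq u$ for all
$A\in\calS$. It contains a power of the ideal
$(\zeta-1,T-1,X_1-1,\ldots,X_d-1)$. We set:
$$\hilb(\calS,u)=\dim_{\F_p}\Lambda/\big(J(\calS,u)+(\zeta-1)\big).$$
This is nondecreasing in $\calS$ and in $u$. It is invariant under
translations of $\calS$, since these come from automorphisms of $\Lambda$
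fixing $\zeta$.

\begin{lem}
\label{lem:hilb}
\begin{enumerate}[(a)]
\setlength\itemsep{0pt}
\item For real $M\geq1$, we have
$\hilb(\calS,Mu)\leq(pM)^{d+1}\hilb(\calS,u)$.
\item If the tubes of $\calS$ have depth $\alpha$, then
$\hilb(\calS,p^\alpha)\leq Cp^{-l(d+1)}\hilb(\calS,p^{\alpha+l})$ for all
integers $l\geq0$.
\item If each tube of $\calS$ belongs to at least $k$ members of a finite
family $(\calS_i)$, then
$\hilb(\calS,u)\leq\frac Ck\sum_i\hilb(\calS_i,u)$ for all positive
integers $u$.
\end{enumerate}
\end{lem}

\begin{proof}
When $M$ is a power of $p$, let $J^{[M]}$ be the ideal generated by the
$M$-th powers of the elements of $J$. The ring $\Lambda/(\zeta-1)$ is
free of rank $M^{d+1}$ over its subring of $M$-th powers. Therefore,
modulo $\zeta-1$, the codimension of $J^{[M]}$ is $M^{d+1}$ times that of
$J$. Now (a) follows from $J(\calS,u)^{[M]}\subset J(\calS,Mu)$, after
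rounding $M$ up to a power of $p$.

For (b), we borrow the Frobenius argument of Hochster and Huneke
\cite{HH}. Set $M=p^l$. By (a), it is enough to prove that:
$$J\big(\calS,(d+3)Mp^\alpha\big)\subset J(\calS,p^\alpha)^{[M]}.$$
Take $\Phi$ in the first ideal and write $\Phi=\sum_e\Phi_e^Mm_e$, where
the $m_e$ represent the monomials modulo $M$-th powers. Changing the
representatives only multiplies the $\Phi_e$ by monomials. So, given
$A\in\calS$, we may compute the $\val_A(\Phi_e)$ with $m_e=\prod
Z_i^{e_i}$, $0\leq e_i<M$. Write also
$\Phi=\sum_e\Psi_e^M\prod(Z_i-1)^{e_i}$. The expansions of these summands
have no term in common, so each summand has valuation at least
$\val_A(\Phi)$. The weights add up to at most $(d+2)p^\alpha$, hence
$\val_A(\Psi_e)\geq p^\alpha$. The same holds for the $\Phi_e$, which are
$\F_p$-linear combinations of the $\Psi_e$.

For (c), set $\ell(\calS,u)=\dim\Lambda/J(\calS,u)$. Multiplication by
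$\zeta-1$ embeds $\Lambda/J(\calS,u-1)$ into $\Lambda/J(\calS,u)$, with
cokernel of dimension $\hilb(\calS,u)$. Thus
$\ell(\calS,u)=\sum_{i=1}^u\hilb(\calS,i)$ and, by (a):
$$u\hilb(\calS,u)\leq\ell(\calS,2u)\leq Cu\hilb(\calS,u).$$
It remains to see that $k\,\ell(\calS,2u)\leq\sum_i\ell(\calS_i,2u)$.
This is Shearer's argument. We may assume $\calS_i\subset\calS$. Impose
the conditions attached to the tubes one after the other, in a fixed
order. The codimension added by a tube within $\calS_i$ is at least the
codimension it adds within $\calS$.
\end{proof}

\subsection{The capacity}

\begin{deftn}
The \emph{capacity} of a set $\calS$ of tubes of shape $(\gamma,\alpha)$
is $\capa(\calS)=p^{-\alpha(d+1)}\hilb(\calS,p^\alpha)$.
\end{deftn}

By Lemma~\ref{lem:hilb}(c), the capacity of a union is at most $C$ times
the sum of the capacities, whatever the number of terms.

\begin{prop}
\label{prop:cap}
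Let $\calS$ be a set of tubes of shape $(\gamma,\alpha)$ and let $\sigma$
be the measure of their union.
\begin{enumerate}[(a)]
\setlength\itemsep{0pt}
\item We have $\sigma\leq(2+\alpha)^C\capa(\calS)$. If $\gamma=\alpha$,
we also have $\capa(\calS)\leq C\sigma$.
\item Assume that each tube of $\calS$ has a proportion at least
$\lambda$ of its slices in a set $\calS'$ of tubes of shape
$(\gamma+l,\alpha)$. Let $\calS^+$ be the set of thickenings of depth
$\alpha'$ of the tubes of $\calS$, where $p^{\alpha'}\geq\lambda
p^\alpha$. Then
$\capa(\calS^+)\leq(2+l)^C\lambda^{-(d+1)}\capa(\calS')$.
\item Assume that each tube of $\calS$ has, for some choice of its
direction, a proportion at least $\mu$ of its strands in a set $\calS'$
of tubes of shape $(\gamma,\alpha+l)$. Then
$\capa(\calS)\leq(2+l)^C\mu^{-1}\capa(\calS')$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{(a)}~For a single ball of depth $\alpha$, the Hilbert function at
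$p^\alpha$ equals $1$. This gives the second claim. For the first one,
Lemma~\ref{lem:val}(a) allows us to replace $\calS$ by the set of balls
of depth $\alpha$ contained in its tubes. Let $\calS_0$ be the set of all
balls of depth $\alpha$. Applying Lemma~\ref{lem:hilb}(c) to the
translates of $\calS$, we get $\sigma\capa(\calS_0)\leq C\capa(\calS)$.
By Lemma~\ref{lem:val}(c), an element of $J(\calS_0,p^\alpha)$ has
valuation at least $u=(1+\alpha)^{-d-1}p^\alpha$ on the unit ball, that
is, it vanishes to order at least $u$ at $(1,\ldots,1)$. Hence
$\hilb(\calS_0,p^\alpha)\geq u^{d+1}/(d+1)!$.

\smallskip\noindent
\emph{(b)}~Parts (c) and (b) of Lemma~\ref{lem:val} give
$J(\calS',p^\alpha)\subset J(\calS^+,\lambda p^\alpha/(1+l))$. We
conclude by Lemma~\ref{lem:hilb}(a) with
$M=(1+l)p^{\alpha'-\alpha}/\lambda$.

\smallskip\noindent
\emph{(c)}~Let $\calS''$ be the set of all strands of the chosen
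partitions. Each of them lies in at least $\mu p^{dl}$ of the translates
of $\calS'$ by the vectors $(0,p^\alpha b)$ with $0\leq b_i<p^l$.
Therefore $\capa(\calS'')\leq C\mu^{-1}\capa(\calS')$. By
Lemma~\ref{lem:val}(c),
$J(\calS'',p^{\alpha+l})\subset J(\calS,p^{\alpha+l}/(1+l)^d)$. We
conclude by parts (a) and (b) of Lemma~\ref{lem:hilb}.
\end{proof}

\section{Proof of the weighted inequality}
\label{sec:proofs}

We fix an integer $s\geq2$, set $P=p^s$ and $N=P^{2n}$, and think of
$P$ as the base of numeration. The constants $C$ and those implied by
$O(\cdot)$ depend only on $p$ and $Q$, while $O_s(\cdot)$ may also depend
on $s$. We will prove Theorem~\ref{theo:main} with
$\exp(O(n\log s)+O_s(1))$ in place of $CN^\varepsilon$. Since
$\log N=2ns\log p$, it will then suffice to take $s$ large.

When $n=O_s(1)$, the function $U=\max w$ is suitable, so we assume that
$n$ is large. We also assume that $\int|F|^2w>0$. The construction
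involves an integer $m\geq1$, the \emph{margin}, which will be chosen in
\S\ref{ssec:isotropic} and satisfies $m=O_s(1)$. We set $h=n-m$.

\subsection{The maximal function}
\label{ssec:maximal}

For $0\leq j\leq h$, we define a function $U_j$ on the tubes of shape
$(2js,(h+j)s)$. When $j=h$ these tubes are balls, and $U_h(A)=\max_Aw$.
When $j<h$, we call \emph{option} a pair $(\lambda,\mu)$ of powers of $p$
such that:
$$P^{-2}\leq\lambda\leq1\quad\text{and}\quad p^{-dl}\leq\mu\leq1,
\qquad\text{where }p^l=\max(1,\lambda P).$$
Its \emph{score} is $\lambda\min(1,\mu p^{rl})$. We define $U_j(A)$ as
the largest product of the score of an option by a number $u$ having the
following property:

\begin{quote}
for some direction $v$ of $A$, a proportion at least $\mu$ of the strands
of depth $(h+j)s+l$ contain a strand of depth $(h+j+1)s$ and direction
$v$, of whose $P^2$ slices a proportion at least $\lambda$ satisfy
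$U_{j+1}\geq u$.
\end{quote}

\noindent
For a long tube $A$, we let $U(A)$ be the value of $U_0$ on the
thickening of $A$ of depth $hs$. Clearly $0\leq U\leq\max w$.

\begin{proof}[Proof of Theorem~\ref{theo:main}(b)]
Set $K_j=\sup_{u>0}u^\nu\capa(\{U_j\geq u\})$. The set $\{U_j\geq u\}$ is
the union of $O(s^2)$ subsets, one for each option. We bound each of them
by applying Proposition~\ref{prop:cap}(b), which is allowed because
$p^l\geq\lambda P$, and then Proposition~\ref{prop:cap}(c). This gives:
$$K_j\leq s^C\,K_{j+1}\cdot\max_{(\lambda,\mu)}\;
\lambda^{\nu-d-1}\,\mu^{-1}\min(1,\mu p^{rl})^\nu.$$
As $\nu\geq d+1-\frac r2\geq1$ and $p^l\leq P\lambda^{1/2}$, each term in
the maximum is at most $\lambda^{-r/2}p^{rl}\leq P^r$. Moreover
$K_h\leq CP^{2m(d+1)}\int w^\nu$ by Proposition~\ref{prop:cap}(a). Hence
$K_0\leq Cs^{Cn}N^{r/2}P^{2m(d+1)}\int w^\nu$, and we conclude by
Proposition~\ref{prop:cap}(a) again.
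\end{proof}

\subsection{A random line}
\label{ssec:line}

For a $p$-adic integer or vector $y$, we write $y_{<\beta}$ for its
representative modulo $P^\beta$ with entries in $[0,P^\beta)$.

We pick $(t,x)$ at random among the representatives modulo $N$, with
probability proportional to $|F|^2w$. We then pick a vector
$\xi=\sum_{\beta<n}\xi_\beta P^\beta$ one digit at a time. Suppose that
the ball $\theta_\beta=\xi_{<\beta}+P^\beta\Z_p^d$ is known. It splits
into $P^d$ balls $\theta_{\beta,b}$ indexed by $b\in(\Z/P\Z)^d$. We
choose $\xi_\beta=b$ with probability $\pi_\beta(b)$, where:
$$\pi_\beta(b)=\frac{|F_{\theta_{\beta,b}}(t,x)|^2}
{\sum_{b'}|F_{\theta_{\beta,b'}}(t,x)|^2},
\qquad\text{and we set}\qquad
\varphi_\beta=\frac{|F_{\theta_\beta}(t,x)|^2}
{\sum_{b'}|F_{\theta_{\beta,b'}}(t,x)|^2}.$$
By induction, $F_{\theta_\beta}(t,x)\neq0$ almost surely, so this makes
sense. The number $\varphi_\beta\in(0,P^d]$ measures the interference at
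level $\beta$. The last ball $\theta=\theta_n$ is a cap and:
\begin{equation}
\label{eq:telescope}
|F(t,x)|^2=|F_\theta(t,x)|^2\prod_{\beta<n}
\frac{\varphi_\beta}{\pi_\beta(\xi_\beta)}.
\end{equation}

Our random line passes through $(t,x)$ with direction $-B\xi$. For
$\alpha\leq\beta+\gamma$, we record partial information on it in the
random variable:
$$[\gamma,\beta,\alpha]=\big(t_{<\gamma},\ \xi_{<\beta},\
(x+(t-t_{<\gamma})B\xi)_{<\alpha}\big).$$
It is a function of $(t,x,\xi_{<\beta})$, and it determines
$[\gamma',\beta',\alpha']$ when none of the indices increases. We will
follow the variables:
$$\sfa_j=[2j,\,h-j+1,\,h+j]\qquad\text{and}\qquad
\sfc_j=[2j,\,h-j+1,\,h+j+1].$$
Knowing $\sfc_j$ amounts to knowing $\sfa_j$ and one more digit
$Y_j\in(\Z/P\Z)^d$ of the position. Let $\tau_j$ be the pair formed by
the digits of $t$ of indices $2j$ and $2j+1$. Then $(\sfc_j,\tau_j)$ and
$(\sfa_{j+1},\xi_{h-j})$ determine each other, so that:
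\begin{equation}
\label{eq:chain}
H(\sfa_j)+H(Y_j\mid\sfa_j)+H(\tau_j\mid\sfc_j)
=H(\sfa_{j+1})+H(\xi_{h-j}\mid\sfa_{j+1}).
\end{equation}

For $m\leq j<h$, the digit $Y_j$ is dual, in the sense of the uncertainty
principle, to the digit of $\xi$ of index $\beta_j=2n-1-h-j=h-j+2m-1$. We
set $\sfg_j=[2j,\beta_j,h+j]$, which determines $\sfa_j$. We denote by
$a_j$ and $g_j$ the conditional laws of $Y_j$ given $\sfa_j$ and $\sfg_j$
respectively. For $\omega\in(\Z/P\Z)^d$, we define the \emph{overlap}:
$$O_\beta(\omega)=\sum_b\min\big(\pi_\beta(b),\pi_\beta(b+\omega)\big).$$

\begin{lem}
\label{lem:phi}
We have $\varphi_{\beta_j}=\phi_j(Y_j)$, where $\phi_j$ is a nonnegative
function on $(\Z/P\Z)^d$, of mean $1$, determined by $\sfg_j$. Its
Fourier coefficients
$\hat\phi_j(\omega)=P^{-d}\sum_y\phi_j(y)\chi(-\omega\cdot y/P)$ satisfy
$|\hat\phi_j(\omega)|^2\leq2\,O_{\beta_j}(\omega)$.
\end{lem}

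\begin{proof}
Write $\beta=\beta_j$. Expanding the phase around $\xi_{<\beta}$ shows
that $|F_{\theta_\beta}(t,x)|$ depends only on $\theta_\beta$, on $t$
modulo $P^{2n-2\beta}$ and on $x+tB\xi_{<\beta}$ modulo $P^{2n-\beta}$.
As $2n-2\beta\leq2j$ and $2n-\beta=h+j+1$, it is a function of
$(\sfg_j,Y_j)$.

Adding $P^{h+j}y$ to $x$, with $\xi$ fixed, leaves $\sfg_j$ unchanged and
adds $y$ to $Y_j$. It multiplies $F_{\theta_{\beta,b}}(t,x)$ by
$\chi(b\cdot y/P)$, up to a unimodular factor independent of $b$. The
denominator of $\varphi_\beta$ is thus the mean over $y$ of its
numerator. Therefore $\phi_j$ is well defined, and
$\phi_j(Y_j+y)=|\sum_bc_b\,\chi(b\cdot y/P)|^2$ with
$|c_b|^2=\pi_\beta(b)$. It follows that
$|\hat\phi_j(\omega)|\leq\sum_b\sqrt{\pi_\beta(b)\pi_\beta(b+\omega)}$.
We write each product as a minimum times a maximum and apply the
Cauchy--Schwarz inequality.
\end{proof}

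\begin{lem}
\label{lem:account}
With $F$ and $F_\theta$ evaluated at $(t,x)$, we have:
\begin{multline*}
\E[\log|F|^2]+H(t,x)\leq\E[\log|F_\theta|^2]+H(\sfa_0)\\
+\sum_{j=m}^{h-1}\Big(H(\tau_j\mid\sfc_j)
+\E\Big[\log\frac{\phi_j(Y_j)}{g_j(Y_j)}\Big]\Big)+O(m\log P).
\end{multline*}
\end{lem}

\begin{proof}
Take the expectation of the logarithm of \eqref{eq:telescope}. The
factors $\varphi_\beta$ with $\beta<2m$ contribute at most $O(m\log P)$,
and the others are the $\phi_j(Y_j)$. The denominators contribute
$\sum_\beta H(\xi_\beta\mid t,x,\xi_{<\beta})$.

Set $I_j=H(Y_j\mid\sfa_j)-H(Y_j\mid\sfg_j)$. By the chain rule:
$$I_j=\sum_{\beta=h-j+1}^{\beta_j-1}
I\big(Y_j\,;\xi_\beta\mid[2j,\beta,h+j]\big).$$
Fix $\beta$ and let $j\geq h-\beta+1$ vary. The pair
$([2j,\beta,h+j],Y_j)$ is determined by $[2j+2,\beta,h+j+1]$, and all
these variables are functions of $(t,x,\xi_{<\beta})$. By
\eqref{eq:filtration}, for $1\leq\beta\leq h$, the terms of index $\beta$
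in $\sum_jI_j$ add up to at most:
$$H(\xi_\beta\mid\sfa_{h-\beta+1})-H(\xi_\beta\mid t,x,\xi_{<\beta}).$$
For each of the $m$ other values of $\beta$, these terms and
$H(\xi_\beta\mid t,x,\xi_{<\beta})$ are $O(\log P)$. Consequently:
$$\sum_{\beta<n}H(\xi_\beta\mid t,x,\xi_{<\beta})+\sum_{j=m}^{h-1}I_j
\leq\sum_{j=0}^{h-1}H(\xi_{h-j}\mid\sfa_{j+1})+O(m\log P).$$
We evaluate the last sum by \eqref{eq:chain}, in which the steps $j<m$
contribute $O(m\log P)$. It remains to note that
$H(Y_j\mid\sfa_j)-I_j=-\E[\log g_j(Y_j)]$ and that
$H(t,x)\leq H(\sfa_h)+O(m\log P)$.
\end{proof}

\subsection{Persistent interference is isotropic}
\label{ssec:isotropic}

We now show that, at most scales where time is really random, the
frequencies shared by $\phi_j$ and $a_j$ are confined to an isotropic
subspace. The mechanism is that the lines through a point, as they
separate, make the law of the position invariant in the directions in
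which they differ. It is reminiscent of Hochman's inverse theorem for
entropy \cite{hochman}.

There is an integer $c$ such that the form $B$ does not vanish modulo
$p^c$ on any direct summand of $\Z_p^d$ of rank $r+1$. Otherwise,
compactness would produce a totally isotropic subspace of dimension
$r+1$.

\begin{deftn}
A subset $\calW$ of $(\Z/P\Z)^d$ is \emph{thin} if, for $0\leq l\leq s$,
it has at most $p^{rl+cd}$ elements killed by $p^l$.
\end{deftn}

\subsubsection{The exact case}

\begin{lem}
\label{lem:exact}
Let $L\geq3$. Let $\tau$, $\eta$, $y$ be random variables modulo
$P^{L+1}$, the first one a scalar and the other two vectors of length
$d$. Assume that $\tau$ is independent of $(\eta,y)$, that $\eta$ is
independent of $(\tau,y-\tau B\eta)$, and that $\tau$ is not almost
surely constant modulo $P^2$. Let $\calW\subset(\Z/P\Z)^d$ be such that,
for each $\omega\in\calW$:
\begin{enumerate}[(i)]
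\setlength\itemsep{0pt}
\item two possible values of $\eta$ differ by $P^i\tilde\omega$, with
$i\leq L-3$ and $\tilde\omega\in\Z_p^d$ a lift of $\omega$;
\item with positive probability, the law of the last digit of $y$ given
$(\eta,y_{<L})$ has a nonzero Fourier coefficient at $\omega$.
\end{enumerate}
Then $\calW$ is thin.
\end{lem}

\begin{proof}
All pairs of possible values of $\tau$ and $\eta$ occur. For such a pair,
the law of $y$ given $\eta$ is the law of $y-\tau B\eta$ given $\tau$,
translated by $\tau B\eta$. The laws of $y$ given $\eta$ are thus
translates of one another. Comparing two values of $\tau$ and two values
of $\eta$, we see that they are invariant under
$(\tau-\tau')B(\eta-\eta')$.

The translations preserving these laws form a subgroup of
$(\Z/P^{L+1}\Z)^d$, \emph{hence a $\Z_p$-module}. As we may choose
$\tau-\tau'$ dividing $P^2$, this module contains $P^{L-1}BW$, where $W$
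is the $\Z_p$-span of the lifts $\tilde\omega$. By the theory of
elementary divisors, there is a direct summand $W'$ of $\Z_p^d$ with
$PW'\subset W\subset W'+P\Z_p^d$. The conditional law of the last digit
of $y$ is then invariant under $BW'$. By (ii), each $\omega\in\calW$
satisfies $\omega\cdot BW'\equiv0\pmod P$.

It follows that $\calW$ lies in the kernel of the form $B$ on $W'/PW'$.
Let $p^{b_i}$, with $0\leq b_i\leq\infty$, be the elementary divisors of
the Gram matrix of $B$ on $W'$. The kernel has
$\prod_ip^{\min(l,b_i)}$ elements killed by $p^l$. By the choice of $c$,
at most $r$ of the $b_i$ are at least $c$. The lemma follows.
\end{proof}

\subsubsection{Choosing the margin}

Write $\hat a_j(\omega)=\sum_ya_j(y)\chi(-\omega\cdot y/P)$ and:
$$\calW_j=\big\{\omega\;:\;|\hat\phi_j(\omega)|>P^{-d}\ \text{ and }\
|\hat a_j(\omega)|>P^{-d}\big\}.$$
Let $1/\kappa_j$ be the conditional probability, given $\sfc_j$, of the
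value taken by $\tau_j$. We say that the step $j$ is \emph{bad} if
$\kappa_j>2$ and $\calW_j$ is not thin.

\begin{prop}
\label{prop:bad}
One can choose $m=O_s(1)$ so that
$\sum_{j=m}^{h-1}\P[\,j\text{ is bad}\,]\leq\frac{4n}s+O_s(1)$.
\end{prop}

\begin{proof}
For each $\omega$, consider the random set
$S_\omega=\{\beta<n:O_\beta(\omega)\geq\frac12P^{-2d}\}$, which does not
depend on $m$. By Lemma~\ref{lem:phi}, $\omega\in\calW_j$ implies
$\beta_j\in S_\omega$. Let $L\geq3$ be a parameter. We discard the at
most $L$ steps with $h-j<L$. We say that a remaining bad step $j$ is of
the \emph{first kind} if, for every $\omega\in\calW_j$, the set
$S_\omega$ meets the interval $D_j=[h-j-L,\,h-j-3]$, and of the
\emph{second kind} otherwise.

\smallskip\noindent
\emph{Steps of the first kind.}
We condition on $\sfb_j=[2j,\,h-j-L,\,h+j-L]$. Define $\tau,\eta,y$
modulo $P^{L+1}$ as the next $L+1$ digits of the three components of
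$\sfb_j$, namely of $t$, of $\xi$ and of $x+(t-t_{<2j})B\xi$. Given
$\sfb_j$, the following holds: $\sfa_j$ amounts to $(\eta,y_{<L})$,
$\sfc_j$ amounts to $(\eta,y)$, $Y_j$ is the last digit of $y$, and
$\tau_j$ is $\tau$ modulo $P^2$. Moreover $(\tau,y-\tau B\eta)$ amounts
to $[2j+L+1,\,h-j-L,\,h+j+1]$.

To any law of $(\tau,\eta,y)$ we attach the quantities:
\begin{align*}
\Delta&=1-\max_{\tau^*}\P[\tau\equiv\tau^*\bmod P^2],\\
\Omega(\omega)&=\sum_{i\leq L-3}\ \sum_{e\bmod P^{i+1}}
\min\big(\P[\eta\equiv e],\,\P[\eta\equiv e+P^i\omega]\big),\\
\Gamma(\omega)&=\E\Big[\,\big|\E[\chi(\omega\cdot Y_j/P)\mid
\eta,y_{<L}]\big|\,\Big],\\
\mathcal I&=I(\tau\,;\eta,y)+I(\eta\,;\tau,y-\tau B\eta).
\end{align*}
They are continuous functions of the law. Given $\sfb_j$, we have three
bounds.

First, $\P[\kappa_j>2]\leq2\Delta$. Indeed, let $\tau^*$ be a most likely
value. The event that $\tau_j=\tau^*$ while
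$\P[\tau_j=\tau^*\mid\sfc_j]<\frac12$ has probability at most
$\P[\tau_j\neq\tau^*]=\Delta$.

Second, $\P[S_\omega\cap D_j\neq\emptyset]\leq2P^{2d}\,\Omega(\omega)$.
Indeed $\pi_\beta$ is the law of $\xi_\beta$ given $(t,x,\xi_{<\beta})$,
and this triple determines $\sfb_j$ when $\beta\in D_j$. The concavity of
the minimum then gives
$\sum_{\beta\in D_j}\E[O_\beta(\omega)]\leq\Omega(\omega)$, and we apply
Markov's inequality.

Third, $\P[\,|\hat a_j(\omega)|>P^{-d}\,]\leq P^d\,\Gamma(\omega)$, again
by Markov's inequality.

The conditional probability that $j$ is bad of the first kind is
therefore at most:
$$\Psi=\sum_{\calW\text{ not thin}}\min\Big(2\Delta,\
\min_{\omega\in\calW}2P^{2d}\Omega(\omega),\
\min_{\omega\in\calW}P^d\Gamma(\omega)\Big).$$
By Lemma~\ref{lem:exact}, $\Psi$ vanishes when $\mathcal I$ does. As the
set of laws is compact, there is a constant $K$, depending on $s$ and
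$L$, such that $\Psi\leq\frac1s+K\mathcal I$.

We now sum $\E[\mathcal I]$ over $j$ and over the margins $m\leq M$, for
some $M$ to be chosen. Write
$\langle\alpha,\beta\rangle=[\alpha-\beta,\beta,\alpha]$ and
$(\alpha,\beta)=(h+j,h-j)$, so that distinct pairs $(m,j)$ give distinct
pairs $(\alpha,\beta)$. We have:
$$\E[\mathcal I]=
I\big(t_{<\alpha-\beta+L+1}\,;\langle\alpha{+}1,\beta{+}1\rangle\mid
\langle\alpha{-}L,\beta{-}L\rangle\big)
+I\big(\xi_{<\beta+1}\,;\langle\alpha{+}1,\beta{-}L\rangle\mid
\langle\alpha{-}L,\beta{-}L\rangle\big).$$
By \eqref{eq:window}, the first terms add up to at most $(L+1)^2\log P$
for each fixed $\alpha-\beta$, and the second terms add up to at most
$d(L+1)^2\log P$ for each fixed $\beta$. The total is at most
$(d+1)(L+1)^2n\log P$. Hence there is $M=M(L)$, depending also on $s$,
such that for some $m\leq M$ the expected number of bad steps of the
first kind is at most $2n/s$.

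\smallskip\noindent
\emph{Steps of the second kind.}
Call \emph{gap} of $S_\omega$ a maximal run of consecutive integers of
$[0,n)$ outside $S_\omega$. Set $G(L)=L+sP^d(2M(L)+2)$. If $j$ is of the
second kind then, for some $\omega$, the interval $D_j$ lies in a gap of
$S_\omega$, while $\beta_j=(h-j-3)+2m+2$ belongs to $S_\omega$. This gap
has length at least $L-2$, and $h-j-3$ is among its last $2M(L)+2$
elements. The gaps longer than $G(L)$ thus account for at most
$P^d(2M(L)+2)\,n/G(L)\leq n/s$ steps. The other steps are at most as many
as the total length, summed over $\omega$, of the gaps whose length lies
in $[L-2,G(L)]$.

Define $L_1=3$ and $L_{i+1}=G(L_i)+3$. The intervals $[L_i-2,G(L_i)]$ are
disjoint, and the total length of all gaps is at most $P^dn$. So there is
an index $i\leq sP^d$ for which the expected total length is at most
$n/s$. We take $L=L_i$, and then $m\leq M(L)$ as above. Both are
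$O_s(1)$.
\end{proof}

\subsection{Comparing the line with the maximal function}

We fix $m$ as in Proposition~\ref{prop:bad}. Let $A_j$ be the tube of
shape $(2js,(h+j)s)$ through $(t,x)$ with direction $v=-B\xi$. The
variable $\sfa_j$ determines $A_j$ together with its $P^d$ strands of
depth $(h+j+1)s$ and direction $v$. The digit $Y_j$ selects one of these
strands, and $\tau_j$ selects the slice $A_{j+1}$ of that strand. The
strands of depth $(h+j)s+l$ correspond to the classes of $Y_j$ modulo
$p^l$. The option $(P^{-2},1)$ shows that
$U_j(A_j)\geq P^{-2}U_{j+1}(A_{j+1})$, and all these numbers are positive
because $w(t,x)>0$.

\begin{lem}
\label{lem:step}
For $m\leq j<h$, we have:
\begin{multline*}
H(\tau_j\mid\sfc_j)+\E\Big[\log\frac{\phi_j(Y_j)}{g_j(Y_j)}\Big]
\leq(d+2)\log P+\E\Big[\log\frac{U_j(A_j)}{U_{j+1}(A_{j+1})}\Big]\\
+d\log P\cdot\P[\,j\text{ is bad}\,]+O(\log s).
\end{multline*}
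\end{lem}

\begin{proof}
We first choose a random option. Let $k_1$ be the number of slices of the
selected strand on which $U_{j+1}\geq U_{j+1}(A_{j+1})$. Let $\lambda$ be
the largest power of $p$ with $\lambda P^2\leq\min(k_1,\kappa_j)$, and
define $l$ by $p^l=\max(1,\lambda P)$. Give each strand of depth
$(h+j+1)s$ a grade, namely the $(\lambda P^2)$-th largest value of
$U_{j+1}$ on its slices. Give each class modulo $p^l$ the largest grade
of its strands. Let $k_2$ be the number of classes graded at least as
high as the class of $Y_j$, and let $\mu$ be the largest power of $p$
with $\mu p^{dl}\leq k_2$. By the definition of $U_j$:
\begin{equation}
\label{eq:option}
U_j(A_j)\geq\lambda\min(1,\mu p^{rl})\,U_{j+1}(A_{j+1}).
\end{equation}

Let $\rho_l$ be the conditional probability, given $\sfa_j$, of the class
of $Y_j$ modulo $p^l$. Applying \eqref{eq:rank} given $\sfc_j$, we get
$\E[\kappa_j/k_1]=O(s)$. Applying it given $\sfa_j$, for each of the
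$2s+1$ possible values of $\lambda$, we get $\E[1/(k_2\rho_l)]=O(s^2)$.
By \eqref{eq:logplus}, both quantities have a $\log^+$ of mean
$O(\log s)$. In particular:
\begin{equation}
\label{eq:time}
H(\tau_j\mid\sfc_j)=\E[\log\kappa_j]
\leq2\log P+\E[\log\lambda]+O(\log s).
\end{equation}

For $0\leq i\leq s$, let $a_{j,i}$ be obtained by averaging $a_j$ on each
class modulo $p^i$, and set $M_i=\sum_y\phi_j(y)a_{j,i}(y)$. Then $M_0=1$
and $M_i\leq P^d$. Given $\sfg_j$, the random variable
$$V_i=\frac{\phi_j(Y_j)\,a_{j,i}(Y_j)}{g_j(Y_j)\,M_i}$$
has mean at most $1$. Hence
$\E[\log\max_iV_i]\leq\log(s+1)$. We have
$a_{j,i}(Y_j)=P^{-d}p^{di}\rho_i$. Using the better of the two indices
$i=0$ and $i=l$, we obtain:
\begin{equation}
\label{eq:space}
\E\Big[\log\frac{\phi_j(Y_j)}{g_j(Y_j)}\Big]\leq d\log P
+\E\Big[\log\min\Big(1,\frac{M_l}{p^{dl}\rho_l}\Big)\Big]+\log(s+1).
\end{equation}

If $l>0$, then $\kappa_j\geq\lambda P^2>P\geq2$. So either $j$ is bad or
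$\calW_j$ is thin. In the latter case, Parseval's formula and the bounds
$|\hat\phi_j|,|\hat a_j|\leq1$ give:
$$M_l=\sum_{p^l\omega=0}\hat\phi_j(\omega)\,\overline{\hat a_j(\omega)}
\leq1+p^{rl+cd}.$$
Thus, whatever $l$ is, $M_lp^{-rl}$ is $O(1)$ if $j$ is not bad, and it
is always at most $P^d$. Finally, since $k_2\leq\mu p^{dl+1}$:
$$\min\Big(1,\frac{M_l}{p^{dl}\rho_l}\Big)\leq
p\cdot\min(1,\mu p^{rl})\cdot\max(1,M_lp^{-rl})\cdot
\max\Big(1,\frac1{k_2\rho_l}\Big).$$
The lemma follows by inserting this in \eqref{eq:space}, adding
\eqref{eq:time} and using \eqref{eq:option}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}(a)]
We sum Lemma~\ref{lem:step} over $j$. By Proposition~\ref{prop:bad}, the
bad steps contribute $O(n)+O_s(1)$. The terms involving the $U_j$
telescope, and we have $U_m(A_m)\leq P^{2m}U_0(A_0)$ and
$U_h(A_h)\geq w(t,x)$. Lemma~\ref{lem:account} then gives:
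\begin{multline*}
\E[\log(|F|^2w)]+H(t,x)\leq\E\big[\log(|F_\theta|^2\,U_0(A_0))\big]
+H(\sfa_0)\\
+n(d+2)\log P+O(n\log s)+O_s(1).
\end{multline*}
By the equality case of \eqref{eq:gibbs}, the left hand side is
$\log\sum_z|F(z)|^2w(z)$, where $z$ runs over the points modulo $N$.

The variable $[0,n,n]$ amounts to the pair formed by the cap $\theta$ and
the long tube $A=A((t,x),\theta)$. It determines $\sfa_0$, as well as
$U_0(A_0)=U(A)$. It also determines $|F_\theta(t,x)|$, which is constant
on $A$, as one sees by expanding the phase. Each long tube has
$P^{n(d+2)}$ points modulo $N$. By \eqref{eq:gibbs} applied to $[0,n,n]$,
the first three terms on the right hand side therefore add up to at most:
$$\log\sum_\theta\sum_z|F_\theta(z)|^2\,U\big(A(z,\theta)\big).$$
This completes the proof.
\end{proof}

\begin{rem}
The proof is specific to $\Q_p$: in Lemma~\ref{lem:exact} we used that a
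subgroup is a submodule, which fails over the other non-archimedean local
fields. Our constants depend on $p$. The loss $N^{r/2}$ in
Theorem~\ref{theo:main} cannot be removed, by
Corollary~\ref{cor:square}. To reach the conjectured restriction exponent
along these lines when $r>0$, one would need caps stretched along
isotropic subspaces, and a way of comparing the caps attached to
different subspaces.
\end{rem}

\appendix
\section{Appendix: Entropy}
\label{app:entropy}

We list here the classical facts used in Section~\ref{sec:proofs}. All
random variables take finitely many values. The \emph{entropy} of $X$ is
$H(X)=-\sum_x\P[X=x]\log\P[X=x]$. One sets $H(X\mid Y)=H(X,Y)-H(Y)$ and
$I(X;Y\mid Z)=H(X\mid Z)-H(X\mid Y,Z)$. The latter is nonnegative and
symmetric in $X$ and $Y$. It vanishes exactly when $X$ and $Y$ are
independent given $Z$.

\subsection*{Chain rules}

If $Y_{i+1}$ determines $Y_i$ for all $i$, then:
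\begin{equation}
\label{eq:filtration}
\sum_{i=0}^{k-1}I(X;Y_{i+1}\mid Y_i)=H(X\mid Y_0)-H(X\mid Y_k).
\end{equation}
Each increment belongs to at most $L+1$ windows of length $L+1$, so:
\begin{equation}
\label{eq:window}
\sum_iI(X;Y_{i+L+1}\mid Y_i)\leq(L+1)\,H(X\mid Y_0).
\end{equation}

\subsection*{Three inequalities}

For a nonnegative function $G$, Jensen's inequality gives:
\begin{equation}
\label{eq:gibbs}
\E[\log G(X)]+H(X)\leq\log\sum_xG(x),
\end{equation}
with equality when the law of $X$ is proportional to $G$. For a
nonnegative random variable $V$, it also gives:
\begin{equation}
\label{eq:logplus}
\E[\log^+V]\leq\log(1+\E[V]).
\end{equation}
Finally, let $X$ have law $\rho$ on a set of $K$ elements, each of which
has a real grade. Let $k(x)$ be the number of elements graded at least as
high as $x$. The $i$-th element in decreasing order has $k\geq i$, so:
\begin{equation}
\label{eq:rank}
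\E\Big[\frac1{k(X)\,\rho(X)}\Big]\leq\sum_x\frac1{k(x)}\leq1+\log K.
\end{equation}

\end{document}
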